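\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title{Zeros of newforms on the imaginary axis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F11; Secondary 11F30, 11K65, 30C15}

\begin{abstract}
We prove unconditionally that almost all newforms of fixed weight and large prime level $q$ have $(\log q)^{1+o(1)}$ zeros on the imaginary axis. In weight two these zeros are the fundamental critical points of Mazur and Swinnerton-Dyer, whose bound for the analytic rank is therefore almost never attained.
\end{abstract}

\maketitle

The zeros of a newform
\[
f(z)=\sum_{n\ge1}\lambda_f(n)n^{(k-1)/2}e^{2\pi inz}
\]
on the imaginary axis were used by B.~Mazur and P.~Swinnerton-Dyer~\cite{MSD} to bound the analytic rank of an elliptic curve, but it has remained unknown, even roughly, how many there are when the level $q$ is large. Related work includes the computations of C.~Delaunay~\cite{Del}, the papers of A.~Ghosh and P.~Sarnak~\cite{GS} and S.~Lester \emph{et al.}~\cite{LMR} on forms of large weight, and those of R.~C.~Baker and H.~L.~Montgomery~\cite{BM}, J.~Jung~\cite{Jung}, and O.~Klurman \emph{et al.}~\cite{KLM} on Fekete polynomials and their automorphic analogues. Baker and Montgomery conjectured that a typical Fekete polynomial of conductor $q$ has about $\log\log q$ zeros in $(0,1)$. Nearly that many are found in \cite{KLM}, where it is remarked that the method extends to automorphic forms. As an upper bound for newforms we know of nothing better than the $O(\sqrt q\log q)$ given by Jensen's formula. We shall see that for newforms the typical number is $(\log q)^{1+o(1)}$.

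Fix an even weight $k\ge2$, let $q$ be a large prime, and let $\F$ be the set of newforms of weight $k$ on $\Gamma_0(q)$. Let $N(f)$ count the zeros of $f(iy)$ with $y>0$, with multiplicity, and let $N^*(f)$ count its sign changes. Put
\[
\LL=\log q,\qquad \ell=\log\log q,\qquad u_0=\log(\sqrt q/2\pi).
\]
Our main result (Theorem~\ref{upper} and Corollary~\ref{lower}) is that
\begin{equation}\label{main}
\frac{\log q}{(\log\log q)^{141}}\le N^*(f)\le N(f)\le(\log q)(\log\log q)^C
\end{equation}
for all but a proportion $O(1/\ell)$ of $\F$. The letters $C$ and $c$ denote positive constants which may change from line to line. They, and the implied constants, depend at most on $k$. A quantity is \emph{negligible} if it is $O(e^{-c\ell^2})$. It remains so after multiplication by $\LL^C$.

We show that a cluster of zeros, and also a long interval without a sign change, force a certain Dirichlet polynomial to be small. We then detect this with a mollifier and a mean square estimate, as in the classical zero density theorems (see \cite[Chapter 9]{Tit}, and \cite{GL} for Dirichlet polynomials). The mollifier contains a barrier of the kind used for multiplicative chaos~\cite{Ber}. Conditioning on the small primes, and replacing smooth cutoffs by Taylor polynomials, are devices taken from A.~J.~Harper~\cite{Har1}, \cite{Har2}. His method was recently used in \cite{HLW} and \cite{XZ} to bound sums of Hecke eigenvalues from above. We need bounds from below.

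We begin with the known facts on which we rely.

\begin{theorem}\label{known}
We have $|\F|\asymp q$. For $f\in\F$ the $\lambda_f(n)$ are real, $|\lambda_f(n)|\le d(n)$, and the zeros of $f(iy)$ are preserved by $y\mapsto1/(qy)$. The order $r(f)$ of $L(s,f)$ at the central point satisfies $r(f)\le N^*(f)$. There is a set $\F'\subset\F$, omitting $O(q/\ell)$ forms, such that for all complex $a_n$
\begin{equation}\label{LS}
\sum_{f\in\F'}\Big|\sum_{n<q}a_n\lambda_f(n)\Big|^2\ll q\ell\sum_{n<q}|a_n|^2 .
\end{equation}
\end{theorem}

\begin{proof}
For the first two sentences see \cite[Chapter 14]{IK}. The third is the bound of \cite{MSD}, an instance of Descartes' rule of signs for the Mellin transform. Let $\F'$ consist of the forms with Petersson norm $\langle f,f\rangle\le q\ell$. We have $\langle f,f\rangle\asymp qL(1,\operatorname{sym}^2f)$ by \cite[Section 2]{ILS}, and $\sum_{f\in\F}L(1,\operatorname{sym}^2f)\ll q$ by the moment estimates of \cite{RW}. So $O(q/\ell)$ forms are omitted.

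No two points of the region $0\le x<1$, $y>1/q$ are equivalent under $\Gamma_0(q)$. Integrating over it, we see that any cusp form $g=\sum b_nn^{(k-1)/2}e^{2\pi inz}$ satisfies $\sum_{n<q}|b_n|^2\ll\langle g,g\rangle$. Since newforms are orthogonal, \eqref{LS} follows by duality.
\end{proof}

It is convenient to restate \eqref{LS}. Let the $\lambda(p)$ be independent random variables with density $\sqrt{4-x^2}/2\pi$ on $[-2,2]$, and define $\lambda(n)$ by $\lambda(1)=1$ and the Hecke relations
\[
\lambda(m)\lambda(n)=\sum_{d\mid(m,n)}\lambda(mn/d^2).
\]
The $\lambda(n)$ are orthonormal. We write $\|\cdot\|_j$ for the $L^j$ norm of a random variable. A \emph{polynomial of length $X$} is a linear combination $D$ of the $\lambda(n)$ with $n\le X$, so that lengths multiply. Substituting $\lambda_f(p)$ for $\lambda(p)$ gives a number $D(f)$, and \eqref{LS} says that
\[
\sum_{f\in\F'}|D(f)|^2\ll q\ell\,\|D\|_2^2\qquad(X<q).
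\]
We also note that if $100\le X\le q$, $|a_n|\le1$, and $a_n=0$ whenever $n$ has a prime factor exceeding $X$, then
\begin{equation}\label{major}
\Big\|\sum a_n\lambda(n)n^{-1/2+1/\log X}\Big\|_8\le\LL^C .
\end{equation}
Indeed, products of the $\lambda(n)$ have nonnegative expectation, so the norm is at most that of the full Euler product, whose factors have eighth moment $1+O(1/p)$.

We write $\widehat g(s)=\int g(x)e^{isx}\,dx$. Let $w(x)$ be a constant multiple of $\exp(1/(x^2+x))$ on $(-1,0)$, and $0$ elsewhere, with $\int w=1$. Then $|w^{(j)}|\le C^{j+1}j!^2$ and $\widehat w(s)\ll\exp(-c\sqrt{|s|})$. For $U\ge1$ and $M=e^u$ we define
\[
A_u(t)=\frac1U\sum_m\frac{\lambda(m)}{m^{1/2+it}}\,w\Big(\frac{\log m-u}{U}\Big),
\]
and we write $A_u(t,f)$ for the same sum formed with $\lambda_f(m)$. The next theorem shows that a cluster of zeros makes this sum small.

\begin{theorem}\label{cluster}
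There is a set $\F''\subset\F'$, omitting $O(q\ell/\LL)$ forms of $\F'$, with the following property. Let $f\in\F''$, $U=1$, $0\le u\le u_0$ and $1\le H\le\LL^2$. Let $x_1,x_2,\dots$ be the zeros of $f(ix/2\pi M)$ in $1\le x\le3H$, listed with multiplicity. If $\sum x_j\ge H^2\ell^{13}$, then
\begin{equation}\label{small}
\max_{H\le t\le3H}|A_u(t,f)|\le e^{-\ell^2}.
\end{equation}
\end{theorem}

\begin{proof}
For $z=x+iy$ with $y\ge q^{-2/3}$ we estimate the terms of $f$ with $n\ge q$ trivially and the others by \eqref{LS}. This gives $\sum_{f\in\F'}y^k|f(z)|^2\ll q\ell e^{-y}$. Hence
\[
\iint_{y\ge q^{-2/3}}y^k|f(z)|^2\,\frac{dx\,dy}{|z|^2}\le\LL^2
\]
for all but $O(q\ell/\LL)$ forms in $\F'$, and this condition defines $\F''$. By subharmonicity on the disc of center $z$ and radius $y/2$, these forms satisfy $y^{k/2}|f(z)|\ll\LL|z|/y$ for $y\ge2q^{-2/3}$. Thus
\[
g(s)=M^{-k/2}f(is/2\pi M)\ll\LL|s|\qquad(\Re s\ge1/2).
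\]
We divide the bounded function $g(s)/s$ by the factors $(s-x_j)/(s+x_j-1)$, which have modulus one on $\Re s=1/2$. By the maximum principle,
\[
|g(1+i\xi)|^2\ll\LL^2(1+\xi^2)\prod_j\Big(1-\frac{2x_j-1}{x_j^2+\xi^2}\Big)\ll\LL^7e^{-\ell^3/2}
\]
for $|\xi|\le H\ell^5$. Now put $h(x)=e^xx^{-k/2-it}w(\log x)$. Fourier inversion gives
\[
A_u(t,f)=\frac{M^{-it}}{2\pi}\int\widehat h(\xi)g(1+i\xi)\,d\xi .
\]
For $|t|\le3H$ we have $h^{(j)}\ll(CH)^jj!^2$, so $\widehat h(\xi)\ll\exp(-c\sqrt{|\xi|/H})$. The range $|\xi|>H\ell^5$ therefore contributes $O(\LL^C\exp(-c\ell^{5/2}))$, and \eqref{small} follows.
\end{proof}

To show that \eqref{small} is rare we construct two mollifiers. Let $r=\lceil\ell^2\rceil$ and let $\Theta(x)$ be the multiple of $(\sin x/x)^{2r}$ with integral $1$. Then $\Theta\ll\ell$, its mass outside $[-1,1]$ is negligible, and $\widehat\Theta$ is supported in $[-2r,2r]$. Put
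\[
\phi(t)=H^{-1}\Theta(t/H-2),\qquad
\Phi=\mathbf 1_{[-\ell^2,1]}*\Theta,\qquad\Psi=\mathbf 1_{[-2,1]}*\Theta .
\]
Thus $\phi$ has negligible mass outside $[H,3H]$, and $\widehat\phi$ vanishes outside $[-2r/H,2r/H]$. The functions $\Phi$ and $\Psi$ lie between $0$ and $1$ on the real line and are entire of exponential type $2r$. They are therefore bounded by $e^{2r|\Im z|}$, and their $j$th derivatives are at most $(2r)^j$ on the real line.

Given an integer $K\ge1$, let
\[
B=\ell^{20},\qquad J=\lceil\ell^8\rceil,\qquad P_j=\exp(Be^j),\qquad Y=P_K^{2J}.
\]
We assume that
\begin{equation}\label{range}
1\le H\le\LL^2,\qquad UH\ge\ell^6,\qquad10(U+\log Y)\le u\le u_0 ,
\end{equation}
which implies $K\le\ell$. With $L_p(t)=(1-\lambda(p)p^{-1/2-it}+p^{-1-2it})^{-1}$, we set
\[
R_-=\prod_{p\le P_0}L_p,\qquad R_j=\prod_{P_0<p\le P_j}L_p,\qquad R=R_K,\qquad R_+=\prod_{P_K<p\le Y^2}L_p .
\]
The \emph{first mollifier} is $V=V_1V_2$, where
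\[
V_1=\frac{R}{\overline{R_-}}\prod_{j=1}^K\Phi(\log|R_j|-j),\qquad V_2=\Psi(\log|R|-K).
\]
We write $W$ for the product of these $K+1$ cutoffs, so that $V=WR/\overline{R_-}$. The \emph{second mollifier} is $V=R^{1/2}$. It is less efficient, but it can be used for $u$ as large as $u_0$.

We must replace the mollifiers by polynomials. Write $\overline{L_p(t)}=L_p(-t)$ and $2\log|L_p(t)|=\log L_p(t)+\log L_p(-t)$, and substitute $\eta p^{-1/2}$ for $p^{-1/2}$ throughout. Then $V_1$, $V_2$ and $R^{1/2}$ become holomorphic functions of $\eta$ in $|\eta|\le2$. On $|\eta|=2$ the products of cutoffs in $V_1$ and $V_2$ are at most $\exp(2rK\sum_j|\Sigma_j|)$, where $\Sigma_j$ is the imaginary part of the contribution of $P_{j-1}<p\le P_j$ to the continuation of $\log|R|$. The $\Sigma_j$ are independent, and each is a sum of independent terms of size $O(p^{-1/2})$ and mean $O(1/p)$. So $\E\exp(\theta|\Sigma_j|)\le\exp(C\theta^2)$ for $\theta\ge1$. Any fixed moment of the Euler products is at most $\LL^C$. Hence the three functions have $L^{16}$ norm at most $\exp(C\ell^7)$ on $|\eta|=2$, and at most $\LL^C$ at $\eta=1$.

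Let a tilde denote the Taylor polynomial of degree $J$ in $\eta$, evaluated at $\eta=1$. By Cauchy's estimates it differs from the function by at most $2^{-J}\exp(C\ell^7)$ in $L^{16}$. For the first mollifier we take $\widetilde V=\widetilde V_1\widetilde V_2$. In both cases $\|V(t)-\widetilde V(t)\|_8$ is negligible, uniformly for real $t$. Moreover $\widetilde V(t)$ is a finite sum of terms $D\cdot(a/b)^{it}$, where $a,b$ are positive integers with $ab\le Y$ and $D$ has length $ab$. For the second mollifier only $a=1$ occurs.

Finally, let $\mathcal P$ be the set of primes in $(M^{2/3},M]$, and define
\[
\Pi(t)=\sum_{p\in\mathcal P}\frac{\lambda(p)\log p}{p^{1/2+it}},\qquad
Q=\int_{-\infty}^\infty\phi(t)A_u(t)\overline{\widetilde V(t)\Pi(t)}\,dt .
\]

\begin{theorem}\label{variance}
Assume \eqref{range}. With the first mollifier, $Q$ has length $M^2Y$, and there is a number $\mu\gg e^K\ell^{-3/2}$ such that
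\begin{equation}\label{first}
\|Q/\mu-1\|_2^2\ll\frac{u}{\ell^5H\log Y}\Big(2+\frac{\ell^{25}}U\Big)^C .
\end{equation}
With the second mollifier and $U=1$, $Q$ has length $2M^2$, and for $\mu=e^{K/2}$ we have
\begin{equation}\label{second}
\|Q/\mu-1\|_2^2\ll\frac{\ell^C\LL^{1/4}u}{H\log Y}.
\end{equation}
\end{theorem}

The proof uses three auxiliary estimates. First, if $T\ge1$, $X\ge2T^2$, and $g$ is supported in $[-T,T]$, then
\begin{equation}\label{sieve}
\sum_{\substack{n>1\\p\mid n\Rightarrow p>X}}\frac{|\widehat g(\pm\log n)|^2}{n}\ll\frac1{\log X}\int|g|^2 .
\end{equation}
To see this we follow Gallagher~\cite{Gal}. On an interval $I$ of length $1/T$ we have $\max_I|\widehat g|^2\ll T\int_I|\widehat g|^2+T^{-1}\int_I|\widehat g\,'|^2$. By the upper bound sieve, the relevant $n$ with $\pm\log n\in I$ have reciprocal sum $O(1/(T\log X))$. Summing over $I$ and using Plancherel's theorem gives \eqref{sieve}.

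Second, $\log L_p(t)=\lambda(p)p^{-1/2-it}+\frac12(\lambda(p)^2-2)p^{-1-2it}+O(p^{-3/2})$. So for boundedly many bounded exponents $a_j$ and any real $t_j$,
\begin{equation}\label{euler}
\E\prod_jL_p(t_j)^{a_j}=1+\sum_{j<h}\frac{a_ja_h}{p^{1+i(t_j+t_h)}}+\sum_j\frac{a_j^2-a_j}{2p^{1+2it_j}}+O(p^{-3/2}).
\end{equation}

Third, the prime number theorem with its classical error term shows that $\sum_{P_{j-1}<p\le P_j}1/p$ differs negligibly from $1$, and that
\begin{equation}\label{pnt}
\sum_{a<p\le b}p^{-1-i\tau}\ll\frac1{|\tau|\log a}\qquad(P_0\le a<b,\ \ 0<|\tau|\le8\LL^2).
\end{equation}

\begin{proof}
The first assertion about length is clear. For the second, the integral contains the factors $\widehat\phi(\log(bp/m))$ with $m<M$, and these vanish unless $bp\le2M$.

We write $X\approx X'$ if $\|X-X'\|_2$ is negligible. By \eqref{major} and H\"older's inequality,
\[
Q\approx\sum_{p\in\mathcal P}\lambda(p)Z_p,\qquad
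Z_p=\frac{\log p}{\sqrt p}\int_H^{3H}\phi(t)A_u(t)\overline{V(t)}p^{it}\,dt .
\]
An integer $m<M$ has at most one prime factor in $\mathcal P$, counting multiplicity. Hence $Z_p=\alpha_p+\sum_{p'\in\mathcal P}\beta_{pp'}\lambda(p')$, where the coefficients depend only on the primes outside $\mathcal P$. Putting $Q_0=\sum_p\beta_{pp}$, we have
\[
\sum_p\lambda(p)Z_p-Q_0=\sum_p\alpha_p\lambda(p)+\sum_{p,p'}\beta_{pp'}\lambda(pp').
\]
By orthonormality this has mean square at most $2\sum_p\E|Z_p|^2$. We apply \eqref{sieve} with $X=M^{2/3}$ and $T=3H$, and use $\int\phi^2\ll\ell/H$. Apart from a negligible term, we obtain
\begin{equation}\label{noise}
\|Q-Q_0\|_2^2\ll\frac{\ell u}H\max_{H\le t\le3H}\|A_u(t)V(t)\|_2^2 .
\end{equation}

To identify $Q_0$, observe that $Q_0=\int_H^{3H}\phi\,\Omega\overline V\,dt$, where
\[
\Omega(t)=\sum_{m<M^{1/3}}\frac{\lambda(m)\omega(m)}{m^{1/2+it}},\qquad
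\omega(m)=\frac1U\sum_{p\in\mathcal P}\frac{\log p}p\,w\Big(\frac{\log mp-u}U\Big).
\]
At negligible cost we replace $V$ by $\widetilde V$ and integrate over the whole line. The terms with $m>Y^2$ then vanish because of the support of $\widehat\phi$, and the same is true with $R_-RR_+$ in place of $\Omega$. For $m\le Y^2$ the condition $p\in\mathcal P$ is redundant by \eqref{range}, so $\omega(m)=1+O(e^{-c\sqrt u})$. Using \eqref{major} and then reversing the replacements, we find that
\begin{equation}\label{Q0}
Q_0\approx\int_H^{3H}\phi\,R_-RR_+\overline V\,dt .
\end{equation}

Next we express the right side of \eqref{noise} in terms of Euler products. We have $A_u(t)=\sum_n\lambda(n)n^{-1/2-it}a(u-\log n)$, where $n<M$ runs over the integers with no prime factor up to $P_K$, and
\begin{align*}
a(x)&=\frac1U\sum_{p\mid m\Rightarrow p\le P_K}\frac{\lambda(m)}{m^{1/2+it}}\,w\Big(\frac{\log m-x}U\Big)\\
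&=\frac1{2\pi}\int\widehat w(Us)e^{ixs}(R_-R)(t+s)\,ds .
\end{align*}
These $\lambda(n)$ are orthonormal, and independent of $a$ and $V$, so
\[
\|A_u(t)V(t)\|_2^2=\sum_n\frac1n\,\E|a(u-\log n)V(t)|^2 .
\]
The term $n=1$ is negligible by \eqref{major}, since $a(u)$ involves only $m>Y=P_K^{2J}$. In the other terms the range $|s|>\ell^5/U$ is negligible, and we apply \eqref{sieve} with $X=P_K$ to the rest. Thus \eqref{noise} gives, again apart from a negligible term,
\begin{equation}\label{noise2}
\|Q-Q_0\|_2^2\ll\frac{\ell^9u}{H\log Y}\max_{H\le t\le3H}\int_{|s|\le\ell^5/U}\E|(R_-R)(t+s)V(t)|^2\,ds .
\end{equation}

From now on $t$ and $t'=t+s$ lie in $[H/2,4H]$, as they do in \eqref{noise2}. We put
\[
\delta=\frac1{B|s|},\qquad\Delta=1+\min(e^K,\delta),
\]
and note that
\begin{equation}\label{integral}
\int_{|s|\le4H}\min(e^K,\delta)\,ds\ll\frac\ell B .
\end{equation}
Let $j\ge0$ be the least integer with $e^j\ge\min(e^K,\delta)$, so that $j\le K$ and $e^j\asymp\Delta$. By \eqref{pnt}, sums of $p^{-1-i\tau}$ over ranges of primes beyond $P_0$ are $O(1/(BH))$ when $\pm\tau$ is $2t$, $2t'$ or $t+t'$. When $\tau=\pm s$, the sum over $P_j<p\le P_K$ is $O(1)$.

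\smallskip
\emph{The first mollifier.} Apart from a negligible term we have $\Phi(x)\le e^{4-2x}$, and so $W(t)\le e^{2j+4}|R_j(t)|^{-2}$ with the same proviso. Hence \eqref{euler} gives
\begin{equation}\label{barrier}
\E\big(|R(t)R(t')|^2W(t)\big)\ll e^{2j}\cdot e^j\cdot e^{2(K-j)}\ll\Delta e^{2K}.
\end{equation}
It also gives
\[
\E|L_p(t')/L_p(t)|^2=1+O\big(p^{-1}\min(1,|s|\log p)+p^{-3/2}\big),
\]
whence $\E|R_-(t')/R_-(t)|^2\ll(2+B|s|)^C$. We insert these bounds in \eqref{noise2}, using $W^2\le W$ and \eqref{integral}, and obtain
\begin{equation}\label{noise3}
\|Q-Q_0\|_2^2\ll\frac{\ell^{10}u\,e^{2K}}{BH\log Y}\Big(2+\frac{\ell^{25}}U\Big)^C .
\end{equation}

By \eqref{Q0} we have $Q_0\approx\int_H^{3H}\phi F\,dt$, where $F=|R|^2WR_+$. Let $\nu=\E|R(t)|^2\asymp e^K$, which does not depend on $t$. Let $G_1,\dots,G_K$ be a random walk with Gaussian steps of mean $0$ and variance $1/2$, and put
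\[
\kappa=\E\Big(\Psi(G_K)\prod_{h=1}^K\Phi(G_h)\Big),\qquad\mu=\kappa\nu .
\]
The event $-1\le G_K\le0$ has probability $\gg K^{-1/2}$. When it occurs, some cyclic shift of the steps has all its partial sums at most $0$. Also, the probability that some $G_h$ is less than $1-\ell^2$ is negligible. Therefore $\kappa\gg K^{-3/2}$ and $\mu\gg e^K\ell^{-3/2}$.

Suppose that $t,t'\in[H,3H]$ and $\delta\le1$. Then $1/(BH)\le2\delta$, so \eqref{euler} and \eqref{pnt} give $\E|R(t)R(t')|^2=\nu^2(1+O(\delta))$. Consider the probability measure with density proportional to $|R(t)R(t')|^2$. Under it the $\lambda(p)$ remain independent. For $P_0<p\le P_K$ the density of $\lambda(p)$ is multiplied by
\[
1+2(c_p+c_p')\lambda(p)p^{-1/2}+O(1/p),
\]
where $c_p=\cos(t\log p)$ and $c_p'=\cos(t'\log p)$. Up to errors $O(p^{-3/2})$, the variable $\log|L_p(t)|$ then has mean
\[
\frac{2c_p(c_p+c_p')}p-\frac{\cos(2t\log p)}{2p},
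\]
variance $c_p^2/p$, and covariance $c_pc_p'/p$ with $\log|L_p(t')|$. By \eqref{pnt}, the $K$ independent vectors
\[
\sum_{P_{h-1}<p\le P_h}\big(\log|L_p(t)|,\ \log|L_p(t')|\big)
\]
have mean $(1,1)+O(\delta)$ and covariance matrix $\frac12I+O(\delta)$. As a function of any one of them, $W(t)W(t')$ has derivatives $O(\ell^9)$ up to the third order.

By Lindeberg's method we may replace the vectors, one prime at a time, by Gaussian vectors with the same means and covariances. The cost is $O(\ell^9\sum_{p>P_0}p^{-3/2})$, which is negligible. Changing the mean and covariance to $(1,1)$ and $\frac12I$ then costs $O(\ell^9\delta)$ for each vector. So $W(t)W(t')$ has mean $\kappa^2+O(\ell^{10}\delta)$ under the new measure. Since $\E R_+(t)\overline{R_+(t')}=1+O(\delta)$, it follows that
\[
\E F(t)\overline{F(t')}=\mu^2+O(\ell^{10}\delta e^{2K}).
\]
The same argument with the density $|R(t)|^2/\nu$, together with $\E R_+(t)=1$, gives $\E F(t)=\mu+O(\ell^{10}e^K/(BH))$. When $\delta>1$ we use \eqref{barrier} and $\E|R_+|^2\ll J$ instead. In every case,
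\[
\E(F(t)-\mu)\overline{(F(t')-\mu)}\ll\ell^{10}e^{2K}\min(e^K,\delta).
\]
By \eqref{integral} and $\phi\ll\ell/H$, we conclude that $\|Q_0-\mu\|_2^2\ll\ell^{12}e^{2K}/(BH)$. Together with \eqref{noise3}, this proves \eqref{first}.

\smallskip
\emph{The second mollifier.} We have $\E|R_-|^2\ll B$, and \eqref{euler} gives $\E(|R(t')|^2|R(t)|)\ll\Delta e^{5K/4}$. So \eqref{noise2} yields
\[
\|Q-Q_0\|_2^2\ll\frac{\ell^Cu\,e^{5K/4}}{H\log Y}.
\]
This time let $F=R\overline R^{1/2}R_+$, which is independent of $R_-$. Since $\widehat\phi(-\log m)=0$ for $m\ge2$, we have $\int\phi R_-\,dt=1$, and so
\[
Q_0-\mu\approx\int_H^{3H}\phi\,R_-\,(F-\mu)\,dt .
\]
Let $t,t'\in[H,3H]$. By \eqref{euler} and \eqref{pnt}, $\E F(t)=\mu(1+O(1/(BH)))$. Likewise $\E F(t)\overline{F(t')}$ is $e^K(1+O(\delta))$ for $\delta\le1$, and is always $O(Je^K\Delta^{5/4})$. Hence
\[
\E(F(t)-\mu)\overline{(F(t')-\mu)}\ll Je^{5K/4}\min(e^K,\delta),
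\]
and $\|Q_0-\mu\|_2^2\ll\ell^Ce^{5K/4}/H$. As $e^K\le\LL$, this proves \eqref{second}.
\end{proof}

To return to newforms we use the inequality
\begin{equation}\label{link}
|Q(f)|\le I(f)\max_{H\le t\le3H}|A_u(t,f)|+\varepsilon(f),
\end{equation}
where
\[
I=\int\phi\,|\widetilde V\Pi|\,dt,\qquad
\varepsilon=\int_{t\notin[H,3H]}\phi\,|A_u\widetilde V\Pi|\,dt .
\]
Both $A_u(t)$ and $\widetilde V(t)\Pi(t)$ have length less than $q$. So by \eqref{LS} and the Cauchy--Schwarz inequality, the average of $I(f)$ over $\F'$ is at most $\LL^C$, and that of $\varepsilon(f)$ is negligible.

\begin{theorem}\label{rare}
Let $U=1$, $\ell^6\le H\le\LL^2$ and $\log H\le u\le u_0$. The number of $f\in\F'$ that satisfy \eqref{small} is
\[
\ll\frac{q\ell^C}H\min\Big(\LL^{1/4},\ \frac{\LL}{u_0-u}\Big).
\]
\end{theorem}

\begin{proof}
By \eqref{link}, a form satisfying \eqref{small} has $|Q(f)|\le\mu/2$, unless it belongs to a negligible proportion of $\F'$. If $Q$ has length less than $q$, then \eqref{LS} shows that $|Q(f)|\le\mu/2$ for only $O(q\ell\|Q/\mu-1\|_2^2)$ forms. It remains to choose $Q$.

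If $u\ge\ell^{40}$, take the second mollifier and the largest $K$ with $\log Y\le u/20$. Then $2M^2<q$, and \eqref{second} gives the bound with $\LL^{1/4}$. This suffices when $u_0-u<\ell^{40}$. If $v=\min(u,u_0-u)\ge\ell^{40}$, we may also take the first mollifier and the largest $K$ with $\log Y\le v/20$. Then $M^2Y<q$ and $u/\log Y\ll\LL/(u_0-u)$, so \eqref{first} gives the other bound.

If $u<\ell^{40}$, we simply take $\widetilde V=1$, for which \eqref{link} and the remarks after it remain valid. The Hecke relations and the support of $\widehat\phi$ give
\[
Q=\mu+\sum_m\sum_{p\in\mathcal P}\frac{\lambda(mp)\log p}{\sqrt{mp}}\,w(\log m-u)\,\widehat\phi\Big(\log\frac pm\Big),
\]
where $\mu=\sum_pw(\log p-u)(\log p)/p\sim1$. Since $M\ge H$, there are $O(M^2r/H)$ nonzero terms. All have $m\asymp p\asymp M$, and each value of $mp$ occurs at most twice. Hence $\|Q-\mu\|_2^2\ll u^2r/H\ll\ell^{82}/H$, which is acceptable.
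\end{proof}

We can now prove the upper bound in \eqref{main}.

\begin{theorem}\label{upper}
For all but $O(q/\ell)$ forms $f\in\F$ we have $N(f)\le\LL\ell^C$.
\end{theorem}

\begin{proof}
By Theorem~\ref{known} it is enough to count the zeros with $y\sqrt q\ge1$. Those with $2\pi y\ge1$ number $O(1)$, by Jensen's formula for $\sum\lambda_f(n)n^{(k-1)/2}\zeta^{n-1}$ in $|\zeta|\le1/2$. For an integer $j\le u_0$, let $n_j(f)$ count the zeros with $e^j\le y\sqrt q\le e^{j+1}$.

Suppose that $\ell^6\le H\le\LL^2$ and $j\ge\log H$, and put $u=u_0-j+\log H$. The zeros counted by $n_j(f)$ then satisfy $H\le2\pi My\le3H$. By Theorems~\ref{cluster} and~\ref{rare},
\begin{equation}\label{tail}
\#\{f\in\F'':n_j(f)\ge H\ell^{13}\}\ll\frac{q\ell^C}H\min\Big(\LL^{1/4},\ \frac\LL{j-\log H}\Big).
\end{equation}

First let $4\ell\le j\le u_0$, so that $j-\log H\ge j/2$. Taking $H=\LL^2$ and discarding $O(q\ell^C/\LL)$ forms, we may assume that $n_j(f)<\LL^2\ell^{13}$ for all these $j$. We then use \eqref{tail} for $O(\ell)$ dyadic values of $H$. Summing over the remaining forms, we obtain
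\[
\sum_f\sum_{4\ell\le j\le u_0}n_j(f)\ll q\ell^C\sum_{1\le j\le u_0}\frac\LL j\ll q\LL\ell^{C+1}.
\]
So the inner sum is at most $\LL\ell^{C+2}$, with $O(q/\ell)$ exceptions.

For the other zeros we take $H=\LL^{1/3}$ and allow $O(q\ell^C\LL^{-1/12})$ exceptions. By \eqref{tail}, $n_j(f)<H\ell^{13}$ for $\log H\le j<4\ell$. By Theorems~\ref{cluster} and~\ref{rare} with $u=u_0$, there are fewer than $H^2\ell^{13}$ zeros with $1\le y\sqrt q\le3H$. These two ranges contribute $O(\LL^{2/3}\ell^{13})$, and every zero has now been counted.
\end{proof}

The first mollifier also produces sign changes, and locates them fairly closely.

\begin{theorem}\label{signs}
Let $U=\ell^{140}$ and $\LL/\ell\le u\le u_0-\LL/\ell$. For all but $O(q/\ell^3)$ forms $f\in\F'$, the function $f(iy)$ changes sign in the interval $e^{-u}<2\pi y<e^{U-u}$.
\end{theorem}

\begin{proof}
Put $\psi(x)=\exp(kx/2-e^x)$ and
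\[
g(v)=e^{-kv/2}f(ie^{-v}/2\pi)=\sum_n\lambda_f(n)n^{-1/2}\psi(\log n-v).
\]
Integrating term by term, we find that
\begin{align*}
S(t)&=\frac1U\int g(v)e^{-itv}w\Big(\frac{v-u}U\Big)\,dv=\int\psi(x)e^{itx}A_{u+x}(t,f)\,dx\\
&=\Gamma(k/2+it)A_u(t,f)+\int\psi(x)e^{itx}D_x(t,f)\,dx,
\end{align*}
where $D_x=A_{u+x}-A_u$. If $g$ does not change sign in $(u-U,u)$, then $|S(t)|\le|S(0)|$, and therefore
\begin{equation}\label{positive}
\max_{1\le t\le3}|A_u(t,f)|\ll\Xi(f)=|A_u(0,f)|+\int\psi(x)\max_{0\le t\le3}|D_x(t,f)|\,dx .
\end{equation}

By orthonormality, $\|A_u(0)\|_2^2\ll1/U$. The coefficients of $D_x$ are $O(|x|U^{-2}m^{-1/2})$, and vanish unless $|\log m-u|\le U+|x|$. We bound the maximum of $|M^{it}D_x|^2$ by the integrals over $[0,3]$ of the squared moduli of $M^{it}D_x$ and its derivative. For $x\le u_0$ the length is less than $q$, so \eqref{LS} gives
\[
\sum_{f\in\F'}\max_{0\le t\le3}|D_x(t,f)|^2\ll q\ell\,(1+|x|)^5/U .
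\]
The range $x>u_0$ contributes negligibly to $\Xi(f)$, because $D_x\ll e^{u+x}$ there. By Minkowski's inequality, $\sum_{f\in\F'}\Xi(f)^2\ll q\ell/U$. So $\Xi(f)\le\ell^{-68}$, with $O(q/\ell^3)$ exceptions.

Now take the first mollifier, with $H=1$ and the largest $K$ for which $\log Y\le\LL/(20\ell)$. Then \eqref{range} holds, $M^2Y<q$, and $\mu\gg\LL\ell^{-31}$. By \eqref{first} we have $\|Q/\mu-1\|_2^2\ll\ell^{-4}$. Hence $|Q(f)|\ge\mu/2$, with $O(q/\ell^3)$ exceptions.

On the other hand, \eqref{euler} gives $\|V_1\|_2^2\ll B^3e^K$. Apart from a negligible term we have $V_2^2\le e^{6-2K}|R|^2$, so $\|V_2\|_2^2\ll e^{-K}$. Also $\Pi$ is independent of $\widetilde V_1$, and $\|\Pi\|_2\ll\LL$. By the Cauchy--Schwarz inequality and \eqref{LS},
\[
\sum_{f\in\F'}I(f)\ll q\ell\,\sup_t\|\widetilde V_1\Pi\|_2\|\widetilde V_2\|_2\ll q\LL\ell^{31}.
\]
Thus $I(f)\le\LL\ell^{34}\ll\ell^{65}\mu$ and $\varepsilon(f)\le1$, again with $O(q/\ell^3)$ exceptions. If a form outside all these exceptional sets satisfied \eqref{positive}, then \eqref{link} would give $Q(f)\ll\ell^{-3}\mu$, a contradiction.
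\end{proof}

This gives the lower bound in \eqref{main}.

\begin{corollary}\label{lower}
For all but $O(q/\ell)$ forms $f\in\F$ we have $N^*(f)\ge\LL/\ell^{141}$.
\end{corollary}

\begin{proof}
Theorem~\ref{signs} applies to at least $\LL/(3U)$ disjoint intervals. By Markov's inequality, all but $O(q/\ell^3)$ forms in $\F'$ change sign in at least half of them.
\end{proof}

It follows that the inequality $r(f)\le N^*(f)$ is usually far from an equality.

\begin{corollary}
Let $k=2$. For all but $O(q/\ell)$ forms $f\in\F$ we have
\[
N^*(f)-r(f)=(\log q)^{1+o(1)} .
\]
\end{corollary}

\begin{proof}
Kowalski and Michel~\cite{KM} proved that $\sum_{f\in\F}r(f)\ll q$. So $r(f)\le\ell$ with $O(q/\ell)$ exceptions, and we apply \eqref{main}.
\end{proof}

We have not determined whether the powers of $\log\log q$ in \eqref{main} can be removed, or whether $N(f)/\log q$ has a limiting distribution. For the upper bound, one obstacle is that \eqref{tail} decays only like $1/H$, which just fails to be integrable. A higher moment of $Q$ would be the natural remedy, but for $M>q^{1/4}$ it is beyond the reach of \eqref{LS}. Our results also say nothing about the newforms attached to elliptic curves, which could all lie in the exceptional set.

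\end{document}
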